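\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{hyp}[thm]{Hypotheses}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Arnold's quadratic form and the lifetime of stable vortices\\
in the point vortex system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ identical point vortices in the plane, drawn independently
from a radially decreasing density with regular tails. Such a density is a
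stable steady state of the Euler equation, but in general it is not a
statistical equilibrium of the particle system. We prove that the mean-field
approximation remains valid, with fluctuations of the initial order of
magnitude, up to times $o(\sqrt N/\log N)$. For the Biot--Savart interaction,
the available estimates stopped at times of order $\log N$. We also show that
smooth radial statistics are frozen on this time interval, as predicted by the
theory of kinetic blocking. The proof uses a function of the operator
associated with Arnold's quadratic form to construct an almost invariant
measure.
\end{abstract}

\section{Introduction}\label{sec1}

The two-dimensional Euler equation is the mean-field limit of the point vortex
system. The error estimates that justify this limit grow exponentially in time,
and give no information on $N$ vortices after a time of order $\log N$. Kinetic
theory predicts much more: a stable steady state of the Euler equation should
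survive in the particle system for a time which is a power of $N$. The purpose
of this paper is to prove such a statement for radially decreasing vortices,
with the true singular interaction and with no smallness assumption. We start
from an idea of Gallay and \v{S}ver\'ak \cite{GS}, who showed that the quadratic
form in Arnold's stability theorem \cite{Arn} remains effective under a
perturbation that destroys the Casimir functionals. In their work the
perturbation is viscosity, and the form serves as a Lyapunov function. Here the
perturbation is the discreteness of the vorticity, and the form is used to build
a measure on the $N$-particle phase space.

\subsection{A model argument}\label{ssec11}

Let $v$ be a smooth divergence-free vector field on an open subset of $\R^d$,
with complete flow $\Phi_t$, and let $\cL=v\cdot\nabla$. If a density $m$
satisfies $\cL m=0$, an event that is unlikely for $m$ at time zero is equally
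unlikely at any later time, however chaotic the flow may be. This principle has
an approximate version in which the error grows only linearly in time.

We consider integrable densities $m=m_0\1_E$, where $m_0\ge0$ is locally
Lipschitz and $E$ is an invariant Borel set. We write $\cL m=\1_E\,\cL m_0$ and
$\dd M=m\dd X$.

\begin{lem}\label{lem:model}
Given $T>0$, let $\cG$ be the set of all $X$ such that $m(\Phi_tX)\ge m(X)/2$
for $|t|\le T$. Then, for any Borel function $G\ge0$ and any $|t|\le T$,
\begin{equation}\label{model}
  M(\cG^c)\,\le\,4T\,\|\cL m\|_{L^1}\,,\qquad
  \int_\cG G\circ\Phi_t\dd M\,\le\,2\int G\dd M\,.
\end{equation}
\end{lem}

\begin{proof}
Since $\Phi_t$ preserves the Lebesgue measure, Rademacher's theorem shows that,
for almost every $X$, the locally Lipschitz function $t\mapsto m(\Phi_tX)$ has
derivative $(\cL m)(\Phi_tX)$ almost everywhere. For almost every $X\notin\cG$
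we thus have $m(X)\le2\int_{-T}^T|\cL m|(\Phi_tX)\dd t$, and the first
inequality follows by integration. For the second one, we use
$m\le2\,m\circ\Phi_t$ on $\cG$ and change variables.
\end{proof}

No derivative of the flow appears in \eqref{model}. Our task is to find a
density that is comparable to the law of the initial data, and for which
$\|\cL m\|_{L^1}$ is small.

\subsection{Point vortices and the mean-field limit}\label{ssec12}

The motion of $N$ vortices of circulation $1/N$ is given by
\begin{equation}\label{PV}
  \dot x_i\,=\,\frac1N\sum_{j\ne i}K(x_i-x_j)\,,\qquad
  K(x)\,=\,\frac1{2\pi}\frac{x^\perp}{|x|^2}\,,\qquad x^\perp=(-x_2,x_1)\,.
\end{equation}
This system defines a global, volume-preserving flow $\Phi_t$ on the set of
configurations $X=(x_1,\dots,x_N)$ of distinct points, see \cite{MP}. We denote
its generator by $\cL$. The quantities
\begin{equation}\label{ZI}
  Z\,=\,\frac1{\sqrt N}\sum_i x_i\,,\qquad I\,=\,\frac1N\sum_i|x_i|^2
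\end{equation}
are conserved. The initial positions are independent with a common density
$\rho$. We write $P_N=\rho^{\otimes N}$ for their law, $\E$ for the expectation
under $P_N$, and $\mu_N=N^{-1}\sum_i\delta_{x_i}$ for the empirical measure.

On bounded time intervals, $\mu_N(t)$ converges to the solution of the Euler
equation with initial vorticity $\rho$, see \cite{Sch,JW,Ser,Ros} for results in
various settings. The quantitative versions rely on Gronwall's lemma and reach,
at best, times of order $\log N$. For Vlasov systems, Han-Kwan and Nguyen
\cite{HN} showed that this time scale cannot be improved near unstable states.
One may ask whether stability, in the sense of Arnold, leads to algebraic times.

If $\rho$ is a Gibbs state, that is, a solution of the mean-field equation of
\cite{CLMP}, one can exploit the exact invariance of the Gibbs measure. Near such
states, Duerinckx and Jabin \cite{DJ} described the onset of the relaxation of a
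tagged vortex for $t\ll N^{1/20}$, following \cite{DSR}. Their analysis needs a
smooth kernel, and they point out that it does not extend to \eqref{PV}. For a
general steady state no invariant measure is available, and Arnold's argument
does not apply directly because $\int\Phi(\mu_N)$ has no meaning for a nonlinear
function $\Phi$. The closest earlier work is that of Caglioti and Rousset
\cite{CR1,CR2,CR3}, who introduced the idea of using nonlinear stability to
extend the validity of the mean-field limit. They reached times $N^{1/8}$ for
homogeneous Vlasov equilibria, and also considered a vortex model. To our
knowledge these estimates require a smooth or regularized interaction, and no
algebraic time scale was known for \eqref{PV} near a steady state which is not a
Gibbs state.

\subsection{Overview of the results}\label{ssec13}

We consider radially decreasing densities $\rho$ that satisfy
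Hypotheses~\ref{hyp} below. Apart from smoothness and strict monotonicity, these
only restrict the behavior at infinity. For instance, $\rho$ may be any such
profile with a Gaussian tail, or an algebraic vortex with sufficiently fast decay.

\subsubsection{Functions of Arnold's operator}

Let $\Omega$ be the angular velocity of the vortex. In suitable variables,
Arnold's form is $\langle\xi,S\xi\rangle$, where $S$ is a selfadjoint compact
perturbation of the multiplication by $\Omega$. All the forms
$\langle\xi,f(S)\xi\rangle$ are conserved by the linearized Euler equation. Since
$\Omega$ is monotone, we can choose $f=g$ in such a way that the local part
$\langle\xi,g(\Omega)\xi\rangle$ is the Hessian of the Boltzmann entropy at
$\rho$. This entropy is the Casimir functional that survives in the particle
system, through Liouville's theorem. In Section~\ref{sec2} we show that the
nonlocal part $g(S)-g(\Omega)$ is a pair interaction with a logarithmic
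singularity. We also deduce from the coercivity theorem of \cite{GS} that the
whole form is coercive, up to translations.

\subsubsection{An almost invariant measure}

In Section~\ref{sec3} we use this pair interaction to correct the product measure
$P_N$. The terms of order one in the Liouville equation then cancel exactly, and
coercivity makes the corrected density integrable. This gives a density $m_N$,
comparable to $P_N$, with $\|\cL m_N\|_{L^1}\le CN^{-1/2}\log N$, see
Theorem~\ref{thm:measure}.

Related ideas appear elsewhere. Approximate invariants that are estimated in
measure were used for oscillator chains in \cite{CM}, and measures weighted by
modified energies for wave equations in \cite{OT}. Physically, our correction is
a form of the dressing of particles described in \cite{Rost}. Exponential bounds
for degenerate sums are central in \cite{JW}, see also \cite{Gr} for point
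vortices at small negative temperature. In our case the interaction is not small.

\subsubsection{The lifetime of the vortex}

The main results are Theorems~\ref{thm:transfer} and \ref{thm:main} in
Section~\ref{sec4}. If $T_N=o(\sqrt N/\log N)$ and $s>1$, then with probability
tending to one
\begin{equation}\label{intro}
  \sup_{|t|\le T_N}\|\mu_N(t)-\rho\|_{H^{-s}}\,\le\,C\sqrt{\frac{\log N}N}\,.
\end{equation}
Moreover, any $o(N)$ vortices remain asymptotically independent in total
variation. For a radial test function $\varphi$, the sum $\sum_i\varphi(x_i)$,
whose statistical fluctuations are of size $\sqrt N$, varies only by $O(1)$ along
the motion. The last property is a rigorous form, on this time scale, of the
\emph{kinetic blocking} predicted for monotone vortices \cite{CL,FC}.

\section{Functions of Arnold's operator}\label{sec2}

Let $\rho(x)=\varrho(|x|^2)$ be a probability density on $\R^2$. If $\varrho$ is
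smooth, the velocity field is $u=K*\rho=\Omega(x)x^\perp$, where
\begin{equation}\label{Om}
  \Omega(x)\,=\,\frac1{2\pi|x|^2}\int_{|y|<|x|}\rho(y)\dd y
  \,=\,\frac12\int_0^1\varrho(\tau|x|^2)\dd\tau\,.
\end{equation}
If $\varrho'<0$, then $\Omega$ is a smooth function of $|x|^2$ with negative
derivative. It decreases from $\Omega_0=\rho(0)/2$ to zero, with
$\Omega\sim(2\pi|x|^2)^{-1}$ at infinity and $|\nabla\Omega|\le C(1+|x|)^{-1}$.
We can therefore define a positive radial function $w$, and a smooth positive
function $g$ on $(0,\Omega_0]$, by
\begin{equation}\label{wg}
  \nabla\rho\,=\,-w(x)\,x\,,\qquad w/\rho\,=\,g(\Omega)\,.
\end{equation}

\begin{hyp}\label{hyp}
The probability density $\rho(x)=\varrho(|x|^2)$ satisfies\\[1mm]
1) $\varrho\in C^\infty([0,\infty))$, and $\varrho'<0$ on $[0,\infty)$;\\[1mm]
2) $g$ extends to a $C^4$ function on $[0,\Omega_0]$, with $g(0)>0$ or
$g'(0)>8\pi$.
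\end{hyp}

These hypotheses are assumed from now on, and all constants may depend on $\rho$.
They imply $\liminf_{|x|\to\infty}|x|^2g(\Omega(x))>4$. Hence there is $\alpha>4$
such that
\begin{equation}\label{decay}
  \rho(x)+(1+|x|)\,|\nabla\rho(x)|\,\le\,C(1+|x|)^{-\alpha}\,,\qquad w\le C\rho\,.
\end{equation}
In particular $I_\rho:=\int|x|^2\rho\dd x<\infty$. We also have, for some $c_0>0$,
\begin{equation}\label{gbounds}
  c_0\,\bigl(g(0)+s\bigr)\,\le\,g(s)\,\le\,c_0^{-1}\bigl(g(0)+s\bigr)\,,
  \qquad 0\le s\le\Omega_0\,.
\end{equation}

\begin{ex}\label{ex}
The Gibbs states solve $\log\rho=a_0-a_1|x|^2-a_2\psi$, where $\psi$ is the
stream function. They correspond exactly to affine functions $g$. If $\rho$
satisfies 1) and coincides with a Gaussian for large $|x|$, then $g$ is constant
near zero and 2) holds. Such a vortex is a Gibbs state only if it is Gaussian
everywhere. For $\rho=\frac{\nu-1}{\pi}(1+|x|^2)^{-\nu}$ we find, with
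$s=(1+|x|^2)^{-1}$,
\[
  2\pi\Omega\,=\,\frac{s-s^\nu}{1-s}\,,\qquad g(\Omega)\,=\,2\nu s\,,\qquad
  g'(0)\,=\,4\pi\nu\,.
\]
So Hypotheses~\ref{hyp} hold for $\nu=3$ and for all $\nu\ge4$, and none of these
vortices is a Gibbs state.
\end{ex}

\subsection{Arnold's form as an operator}\label{ssec21}

We remove the angular mean from the Green function of $-\Delta$, and set
\begin{equation}\label{Gam}
  \Gamma(x,y)\,=\,-\frac1{2\pi}\log\frac{|x-y|}{\max(|x|,|y|)}\,,\qquad
  \ell(x,y)\,=\,\log\frac{2\pi}{|\vartheta(x,y)|}\,,
\end{equation}
where $\vartheta(x,y)\in[-\pi,\pi]$ is the angle between $x$ and $y$. The ratio in
\eqref{Gam} lies between $|\vartheta|/\pi$ and $2$, so that
\begin{equation}\label{Gambd}
  |\Gamma|\le\ell\,,\qquad |\Gamma|\le C\Bigl(1+\frac{|x|}{|x-y|}\Bigr)\,,\qquad
  |\nabla_x\Gamma|\le\frac C{|x-y|}\,.
\end{equation}
Let $V$ be the Hilbert--Schmidt operator on $L^2(\R^2)$ with kernel
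$w(x)^{1/2}\Gamma(x,y)w(y)^{1/2}$. It vanishes on radial functions, and equals
$w^{1/2}(-\Delta)^{-1}w^{1/2}\ge0$ on functions with zero angular mean. We define
\[
  S\,=\,\Omega-V\,.
\]
For $\eta=w^{1/2}\xi$, the Euler equation linearized at $\rho$ reads
$\partial_t\xi+\partial_\theta S\xi=0$, where $\partial_\theta=x^\perp\cdot\nabla$
commutes with $S$. If $\xi$ has zero angular mean, then
$\langle\xi,S\xi\rangle=2J(\eta)$, where
\[
  J(\eta)\,=\,\frac12\int\frac\Omega w\,\eta^2\dd x
  +\frac1{4\pi}\iint\log|x-y|\,\eta(x)\eta(y)\dd x\dd y
\]
is Arnold's quadratic form. In view of \eqref{decay}, the following result applies.

\begin{thm}[{\cite[Theorem~2.5 and Remark~2.7]{GS}}]\label{thm:GS}
There exists $\gamma>0$ with the following property. If $\eta$ has zero angular
mean and $\int(\Omega/w)\eta^2\dd x<\infty$, then $J(\eta)\ge0$. If in addition
$\int x\,\eta\dd x=0$, then $2J(\eta)\ge\gamma\int(\Omega/w)\eta^2\dd x$.
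\end{thm}

It follows that $0\le S\le\Omega_0$. Since
$(\Omega/w)\partial_j\rho=-\partial_j\psi$, we have $J(\partial_j\rho)=0$, hence
$J(\eta+a\cdot\nabla\rho)=J(\eta)$ for $a\in\R^2$ by nonnegativity. For
$a=\int x\eta\dd x$, the function $\eta+a\cdot\nabla\rho$ has vanishing first
moments. As $S=\Omega$ on radial functions, we obtain $\gamma_1\in(0,1]$ such that
\begin{equation}\label{Scoer}
  \langle\xi,S\xi\rangle+\Bigl|\int x\,w^{1/2}\xi\dd x\Bigr|^2\,\ge\,
  \gamma_1\langle\xi,\Omega\xi\rangle\,,\qquad\hbox{for all }\xi\in L^2(\R^2)\,.
\end{equation}

\subsection{The pair interaction associated with a function of $S$}\label{ssec22}

\begin{prop}\label{prop:kernel}
Let $f\in C^4([0,\Omega_0])$ be real-valued. Then $f(S)-f(\Omega)$ is an integral
operator with kernel $w(x)^{1/2}b(x,y)w(y)^{1/2}$. The function $b=b_f$ is real,
symmetric, locally Lipschitz off the diagonal, and invariant under the
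simultaneous action of $O(2)$. It has zero angular mean in each variable, and
\begin{equation}\label{bbd}
  |b|\le C\ell\,,\qquad|\nabla_xb|\le C\Bigl(1+\frac1{|x-y|}\Bigr)\,,\qquad
  |\nabla_xb\cdot K(x-y)|\le C\,\frac{\ell+|x|^{-1}}{|x-y|}\,.
\end{equation}
The map $y\mapsto b(\cdot,y)\in L^4(\rho)$ is continuous and tends to zero at
infinity.
\end{prop}

The proof is given in Section~\ref{ssecA2}. The next identity is responsible for
the main cancellation.

\begin{lem}\label{lem:sym}
The following function is symmetric in $(x,y)$:
\begin{equation}\label{Fdef}
  F(x,y)\,=\,f(\Omega(x))\,\Gamma(x,y)+\Omega(x)\,b(x,y)
  +\int b(x,z)\,\Gamma(z,y)\,w(z)\dd z\,.
\end{equation}
\end{lem}

\begin{proof}
The function $w(x)^{1/2}F(x,y)w(y)^{1/2}$ is real, and is the kernel of
\[
  f(\Omega)V+\Omega\bigl(f(S)-f(\Omega)\bigr)+\bigl(f(S)-f(\Omega)\bigr)V
  \,=\,f(S)\Omega+\Omega f(S)-Sf(S)-\Omega f(\Omega)\,.
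\]
The right-hand side is selfadjoint.
\end{proof}

We now take $f=g$, and denote by $B$ the operator on $L^2(\rho)$ defined by
$Bh(x)=\int b_g(x,y)h(y)\rho(y)\dd y$.

\begin{prop}\label{prop:coer}
There exist $\kappa\in(0,1)$ and $\Lambda>0$ such that, for all real
$h\in L^2(\rho)$,
\begin{equation}\label{coer}
  \langle h,Bh\rangle_\rho+\Lambda\Bigl|\int x\,h\rho\dd x\Bigr|^2\,\ge\,
  -(1-\kappa)\,\|h\|_\rho^2\,.
\end{equation}
\end{prop}

\begin{proof}
All terms are continuous on $L^2(\rho)$, so we may assume that $h$ has compact
support. Let $\xi=w^{-1/2}\rho h$. By \eqref{wg} we have
$\|h\|_\rho^2=\langle\xi,g(\Omega)\xi\rangle$, hence
$\|h\|_\rho^2+\langle h,Bh\rangle_\rho=\langle\xi,g(S)\xi\rangle$. The spectrum of
$S$ lies in $[0,\Omega_0]$, so \eqref{gbounds} gives $g(S)\ge c_0(g(0)+S)$. Using
\eqref{Scoer} and \eqref{gbounds} again, we find
\[
  \langle\xi,g(S)\xi\rangle+c_0\Bigl|\int x\,w^{1/2}\xi\dd x\Bigr|^2\,\ge\,
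  c_0\gamma_1\bigl\langle\xi,(g(0)+\Omega)\xi\bigr\rangle\,\ge\,
  c_0^2\gamma_1\|h\|_\rho^2\,.\qedhere
\]
\end{proof}

\section{An almost invariant measure}\label{sec3}

For $f\in C^4([0,\Omega_0])$, let $U_f$ be a radial function with
$\nabla U_f=f(\Omega)x$, and let
\begin{equation}\label{Psi}
  Q_f\,=\,\frac1{2N}\sum_{i\ne j}b_f(x_i,x_j)\,,\qquad
  \Psi_f\,=\,\sum_iU_f(x_i)+Q_f\,.
\end{equation}
Since $b_f\in L^2(\rho\otimes\rho)$ has zero mean in each variable, $\E Q_f^2$ is
bounded uniformly in $N$. By \eqref{wg} we can take $U_g=-\log\rho$. Given
$\delta>0$, we define
\[
  W=e^{-Q_g-\Lambda|Z|^2}\,,\qquad D=\|\mu_N-\rho\|_{H^{-4}}^2\,,\qquad
  \cU=\{D\le\delta\,,\ I\le I_\rho+\delta\}\,.
\]
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on
$[1,\infty)$. Our density is
\begin{equation}\label{mN}
  m_N\,=\,\rho^{\otimes N}\,W\,\chi(D/\delta)\,\1_{\{I\le I_\rho+\delta\}}\,,
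  \qquad \dd M_N=m_N\dd X\,.
\end{equation}
It has the form considered in Section~\ref{ssec11}, and we do not normalize it.
The cutoff is needed because \eqref{coer} only gives information near $\rho$.

\begin{thm}\label{thm:measure}
There exist $\delta>0$, $q>1$ and $C>0$ such that, for $N$ large enough,
\begin{align}
  M_N(A)\,&\le\,C\,P_N(A)^{1/q}\quad\hbox{for all Borel sets }A\,,\label{M1}\\
  \|\cL m_N\|_{L^1}\,&\le\,C\,N^{-1/2}\log N\,,\label{M2}\\
  \int|\cL\Psi_f|\dd M_N\,&\le\,C_f\,N^{-1/2}\log N\quad\hbox{for all }
  f\in C^4([0,\Omega_0])\,.\label{M3}
\end{align}
Moreover $\limsup_{N\to\infty}P_N\bigl(m_N<L^{-1}\rho^{\otimes N}\bigr)\le C/\log L$
for all $L>1$.
\end{thm}

The proof has an algebraic part and a probabilistic part, which we treat
separately. Two standard inequalities, \eqref{vBE} and \eqref{SG}, are recalled
in Section~\ref{ssecA1}.

\subsection{Approximate conservation laws}\label{ssec31}

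A function of several variables is called \emph{degenerate} if it has zero mean
with respect to $\rho$ in each of them. The symbol $\sum^*$ denotes a sum over
distinct indices.

\begin{prop}\label{prop:cons}
For any $f\in C^4([0,\Omega_0])$ we have, almost everywhere,
\begin{equation}\label{LPsi}
  \cL\Psi_f\,=\,\frac1{N^2}\sum\nolimits^*h_2(x_i,x_j)
  +\frac1{N^2}\sum\nolimits^*h_3(x_i,x_j,x_l)\,.
\end{equation}
The kernels $h_2,h_3$ are degenerate and independent of $N$. They satisfy
$h_2\in L^{3/2}(\rho^{\otimes2})$ and
$\|h_3\|_{L^r(\rho^{\otimes3})}\le C(2-r)^{-2/r}$ for $3/2\le r<2$.
\end{prop}

\begin{proof}
We write $b=b_f$, and let $\partial_\theta$ act on the first variable. Since
$x\cdot K(x-y)=\partial_\theta\Gamma(x,y)$,
\begin{equation}\label{LU}
  \cL\sum_iU_f(x_i)\,=\,\frac1N\sum\nolimits^*f(\Omega(x_i))\,
  \partial_\theta\Gamma(x_i,x_j)\,.
\end{equation}
To compute $\cL Q_f$, we introduce
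\begin{align*}
  \tau(x,y,z)&=\nabla_xb(x,y)\cdot\bigl(K(x-z)-u(x)\bigr)\,,&
  \bar\tau(y,z)&=\int\tau(x,y,z)\rho(x)\dd x\,,\\
  d(x,y)&=\Omega(x)\,\partial_\theta b(x,y)+\bar\tau(x,y)\,,&
  h_3(x,y,z)&=\tau(x,y,z)-\bar\tau(y,z)\,,
\end{align*}
and $h_2(x,y)=\nabla_xb(x,y)\cdot K(x-y)-2d(x,y)$. By the symmetry of $b$,
\[
  \cL Q_f\,=\,\frac1{N^2}\sum_{i\ne j}\sum_{l\ne i}\nabla_xb(x_i,x_j)\cdot K(x_i-x_l)\,.
\]
We separate the term $l=j$ from the $N-2$ other ones, in which we insert
$K=u+(K-u)$. This gives
\begin{equation}\label{LQ}
  \cL Q_f\,=\,\frac1N\sum\nolimits^*d(x_i,x_j)+\frac1{N^2}\sum\nolimits^*h_2(x_i,x_j)
  +\frac1{N^2}\sum\nolimits^*h_3(x_i,x_j,x_l)\,.
\end{equation}

\smallskip\noindent{\bf Claim 1:} The right-hand side of \eqref{LU} cancels the
first sum in \eqref{LQ}.\\
The term containing $u$ does not contribute to $\bar\tau$, because it is an
angular derivative. We integrate the other term by parts, using
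${\rm div}\,K=0$ and \eqref{wg}:
\[
  \bar\tau(x,y)\,=\,\int b(z,x)\,w(z)\,z\cdot K(z-y)\dd z
  \,=\,\partial_\theta\int b(x,z)\,\Gamma(z,y)\,w(z)\dd z\,.
\]
For the last equality, rotation invariance was used twice to move the angular
derivative from $z$ to $y$, and then from $y$ to $x$. The sum of the two
expressions in the claim is thus $N^{-1}\sum^*\partial_\theta F(x_i,x_j)$, with
$F$ as in \eqref{Fdef}. Since $F$ is symmetric and rotation invariant,
$\partial_\theta F$ is antisymmetric, and the sum vanishes.

\smallskip\noindent{\bf Claim 2:} The kernels $h_2$ and $h_3$ are degenerate.\\
If $\sigma\in O(2)$ is a reflection, then $K(\sigma x)=-\sigma K(x)$ and
$u(\sigma x)=-\sigma u(x)$. Hence $h_2(\sigma x,\sigma y)=-h_2(x,y)$, and the
claim for $h_2$ follows by choosing $\sigma$ to fix $x$ or $y$. The function
$\tau$ has zero mean in $y$ because $b$ does, and in $z$ because $u=K*\rho$. The
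same is then true of $\bar\tau$, and $h_3$ has zero mean in $x$ by construction.

\smallskip
Finally, \eqref{bbd} gives $|\tau|\le C(1+|x-y|^{-1})(1+|x-z|^{-1})$. Integrating
first in $y$ and $z$, we get $\|\tau\|_{L^r}^r\le C(2-r)^{-2}$, and
$\|\bar\tau\|_{L^r}\le\|\tau\|_{L^r}$. This proves the bound on $h_3$. The bound on
$h_2$ follows from the last two estimates in \eqref{bbd}, since $\ell$ belongs to
$L^p(\rho^{\otimes2})$ for all $p<\infty$.
\end{proof}

\subsection{Integrability of the weight}\label{ssec32}

The remainder \eqref{LPsi} has few finite moments, and the same is true of $W$.
H\"older's inequality alone is therefore not sufficient to prove \eqref{M3}. We
show instead that the poorly integrable part of $W$ can be made independent of a
fixed fraction of the vortices.

\begin{prop}\label{prop:fact}
There exist $p\in(1,3/2]$, $\delta>0$, $\ve\in(0,1/2)$ and $C>0$ with the
following property. For $N$ large and $k=\lceil\ve N\rceil$, we have
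$W\1_\cU\le W_1W_2$, where $W_1$ depends only on $x_{k+1},\dots,x_N$ and
\[
  \|W_1\|_{L^p(P_N)}\le C\,,\qquad\|W_2\|_{L^q(P_N)}\le C\,,\qquad q=\frac{2p}{p-1}\,.
\]
\end{prop}

We use a finite-dimensional approximation of $b=b_g$. Given $n\ge1$, we partition
the plane into \emph{cells}. These are the intersections of the $2n$ sectors
$\{\pi l/n\le\arg x<\pi(l+1)/n\}$ with the annuli $\{j/n\le|x|<(j+1)/n\}$ for
$0\le j<n^2$, and with $\{|x|\ge n\}$. Let $\Pi_n$ be the associated conditional
expectation with respect to $\rho$, and let
\[
  b_n=(\Pi_n\otimes\Pi_n)b\,,\qquad r_n=b-b_n\,,\qquad\zeta_n(x)=x-\Pi_nx\,.
\]
Then $b_n$ and $r_n$ are degenerate, and $\zeta_n$ is odd. The contractions
$\Pi_n$ converge strongly to the identity in $L^2(\rho)$ and in $L^4(\rho)$. By
Proposition~\ref{prop:kernel}, the map $y\mapsto b(\cdot,y)\in L^4(\rho)$ is
uniformly continuous, vanishes at infinity, and has relatively compact range.
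Therefore
\begin{equation}\label{an}
  a_n\,:=\,\sup_y\|r_n(\cdot,y)\|_{L^4(\rho)}+\|\zeta_n\|_{L^2(\rho)}
  \,\xrightarrow[n\to\infty]{}\,0\,.
\end{equation}
We set $Q'=(2N)^{-1}\sum^*r_n(x_i,x_j)$ and $Z'=N^{-1/2}\sum_i\zeta_n(x_i)$. Let
$\mathcal{V}_n$ be the event that $\mu_N(\Delta)\le2\rho(\Delta)$ for every cell
$\Delta$, and that $\int|\zeta_n|^2\dd\mu_N\le2a_n^2$. The following lemma is
proved in Section~\ref{ssecA3}.

\begin{lem}\label{lem:exp}
Given $\lambda>0$, if $n$ is large enough then
$\E\bigl[e^{-\lambda Q'}\1_{\mathcal{V}_n}\bigr]\le2$ and
$\E\bigl[e^{\lambda|Z'|^2}\1_{\mathcal{V}_n}\bigr]\le2$ for all $N$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:fact}]
The constants are chosen in the order $p,n,\delta_1,\ve,\delta$. With $\kappa$ as
in \eqref{coer}, fix $p\in(1,3/2]$ such that $\theta:=p(1-\kappa/2)<1$. Then fix
$n$ so that Lemma~\ref{lem:exp} applies with $\lambda=3q$ and with
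$\lambda=3q\Lambda$.

Let $\F\subset L^2(\rho)$ be the finite-dimensional space of functions that are
constant on cells and have zero mean. If $x$ belongs to the cell $\Delta$, we set
$e(x)=\rho(\Delta)^{-1}\1_\Delta-1\in\F$, so that $\langle e(x),h\rangle_\rho=h(x)$
for $h\in\F$. Under $\rho$, the vector $e(x)$ is centered, has identity
covariance, and is bounded by a constant $L_n$. With $Y=N^{-1/2}\sum_ie(x_i)$ we
have
\[
  Q_g=\frac12\langle Y,BY\rangle_\rho-\frac1{2N}\sum_ib_n(x_i,x_i)+Q'\,,\qquad
  Z=\int x\,Y\rho\dd x+Z'\,.
\]
Using $|Z|^2\ge\frac12|\int xY\rho\dd x|^2-|Z'|^2$ and \eqref{coer}, we obtain
\[
  W\,\le\,C_n\exp\Bigl(\frac{1-\kappa}2\|Y\|^2\Bigr)\,e^{-Q'}e^{\Lambda|Z'|^2}\,.
\]
We decompose $Y=Y_1+Y_2$, where $Y_1$ collects the indices $i>k$ and $Y_2$ the
indices $i\le k$. Then
$(1-\kappa)\|Y\|^2\le(1-\kappa/2)\|Y_1\|^2+2C_\kappa\|Y_2\|^2$ for some
$C_\kappa>0$. Given $\delta_1\in(0,1/2)$, we define
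\[
  W_1=e^{\theta\|Y_1\|^2/(2p)}\,\1_{\{\|Y_1\|\le\delta_1\sqrt N\}}\,,\qquad
  W_2=C_n\,e^{C_\kappa\|Y_2\|^2}e^{-Q'}e^{\Lambda|Z'|^2}\1_{\mathcal{V}_n}\,.
\]

To estimate $W_1$, let $G$ be an independent standard Gaussian vector in $\F$. If
$\|y\|\le\delta_1\sqrt N$ and $N$ is large, a translation of $G$ shows that
\[
  e^{\theta\|y\|^2/2}\,\le\,2\,\E_G\Bigl[e^{\sqrt\theta\langle G,y\rangle}
  \1_{\{\|G\|\le2\delta_1\sqrt N\}}\Bigr]\,.
\]
By Taylor's formula,
$\log\int e^{\langle h,e(x)\rangle}\rho\dd x\le\frac12(1+C_n'\|h\|)\|h\|^2$ for
$\|h\|\le1$. Taking $y=Y_1$ and $h=\sqrt{\theta/N}\,G$, we deduce
\[
  \E W_1^p\,\le\,2\,\E_G\exp\Bigl(\frac\theta2(1+2C_n'\delta_1)\|G\|^2\Bigr)\,.
\]
We fix $\delta_1$ so small that the right-hand side is finite.

Next we fix $\ve$ so small that $2\ve L_n\le\delta_1/2$ and, by \eqref{SG}, that
$\E e^{3qC_\kappa\|Y_2\|^2}\le2$ for large $N$. H\"older's inequality and
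Lemma~\ref{lem:exp} then give $\|W_2\|_{L^q}\le C$. Moreover
$\|Y_2\|\le\delta_1\sqrt N/2$.

It remains to choose $\delta$. Suppose that probability measures $\mu$ converge
to $\rho$ in $H^{-4}$, with $\limsup\int|x|^2\dd\mu\le I_\rho$. Then they converge
weakly, and $|x|^2$ is uniformly integrable. As the cells have negligible
boundaries, $\mu(\Delta)\to\rho(\Delta)$ for each cell, and
$\int|\zeta_n|^2\dd\mu\to\int|\zeta_n|^2\rho\dd x$. So there is $\delta>0$,
independent of $N$, such that $\cU\subset\mathcal{V}_n$ and
$\|Y\|\le\delta_1\sqrt N/2$ on $\cU$. On that set we have
$\|Y_1\|\le\delta_1\sqrt N$, hence $W\le W_1W_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:measure}}\label{ssec33}

Since $1/p+2/q=1$, Proposition~\ref{prop:fact} and H\"older's inequality give
\begin{equation}\label{WA}
  \E\bigl[W\1_\cU\1_A\bigr]\,\le\,C\,P_N(A)^{1/q}\,.
\end{equation}
This implies \eqref{M1}, because $m_N\le\rho^{\otimes N}W\1_\cU$.

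To prove \eqref{M3}, we denote by $R_2,R_3$ the two terms in the right-hand side
of \eqref{LPsi}. Let $R_2^k,R_3^k$ be the same expressions with all indices
restricted to $\{1,\dots,k\}$. For $j=2,3$, the quantity $R_j$ is the average of
the analogues of $R_j^k$ over all subsets of $k$ indices, multiplied by
$\binom Nj/\binom kj\le C$. The function $W\1_\cU$ is symmetric, and $W_1$ is
independent of $R_j^k$. Therefore
\[
  \E\bigl[W\1_\cU|R_j|\bigr]\,\le\,C\,\E\bigl[W_1W_2|R_j^k|\bigr]\,\le\,
  C\,\|W_2\|_{L^{q/2}}\|W_1\|_{L^p}\|R_j^k\|_{L^p}\,\le\,C\,\|R_j^k\|_{L^{3/2}}\,.
\]
By \eqref{vBE} we have $\|R_2^k\|_{L^{3/2}}\le CN^{-2/3}$. With $r=2-1/\log N$, we
also have
\[
  \|R_3^k\|_{L^{3/2}}\,\le\,\|R_3^k\|_{L^r}\,\le\,CN^{3/r-2}(2-r)^{-2/r}
  \,\le\,CN^{-1/2}\log N\,.
\]
This gives \eqref{M3}.

As $Z$ is conserved and $\rho^{\otimes N}e^{-Q_g}=e^{-\Psi_g}$, we find
\begin{equation}\label{Lm}
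  \cL m_N\,=\,-m_N\,\cL\Psi_g+\delta^{-1}\rho^{\otimes N}W\,\chi'(D/\delta)\,
  \1_{\{I\le I_\rho+\delta\}}\,\cL D\,.
\end{equation}
The first term is controlled by \eqref{M3}. Since $K$ is odd, any smooth function
$\varphi$ satisfies
\begin{equation}\label{weak}
  \Bigl|\cL\int\varphi\dd\mu_N\Bigr|=\frac1{2N^2}\Bigl|\sum\nolimits^*K(x_i-x_j)\cdot
  \bigl(\nabla\varphi(x_i)-\nabla\varphi(x_j)\bigr)\Bigr|\le C\|\nabla^2\varphi\|_{L^\infty}\,.
\end{equation}
Applied to the Fourier modes, this shows that $|\cL D|\le C$. By \eqref{SG} in the
space $H^{-4}$, we have $P_N(D\ge\delta/2)\le2e^{-cN}$. So \eqref{WA} shows that
the last term in \eqref{Lm} is exponentially small in $L^1$, and \eqref{M2}
follows.

Finally $P_N(I>I_\rho+\delta)\to0$ by the law of large numbers. Since
$\E|Q_g|+\Lambda\E|Z|^2\le C$, Markov's inequality gives
$P_N(W<L^{-1})\le C/\log L$. This proves the last assertion. \qed

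\section{The lifetime of the vortex}\label{sec4}

We return to the solution $X(t)=\Phi_tX$ of \eqref{PV} with independent initial
positions. Our first result says that an event which is unlikely for $P_N$
remains unlikely for the law of $X(t)$.

\begin{thm}\label{thm:transfer}
Assume Hypotheses~\ref{hyp}. There exists $q>1$ such that the following holds.
For any $\ve>0$ there are $c,L>0$ and, for all large $N$, a symmetric set $\cG_N$
of initial configurations, such that $P_N(\cG_N)\ge1-\ve$ and
\begin{equation}\label{transfer}
  P_N\bigl(\cG_N\cap\{X(t)\in A\}\bigr)\,\le\,L\,P_N(A)^{1/q}\,,\qquad
  \hbox{for }\ |t|\le\frac{c\sqrt N}{\log N}
\end{equation}
and all Borel sets $A$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:measure}, there is $L_0$ such that the set
$\{m_N\ge L_0^{-1}\rho^{\otimes N}\}$ has probability at least $1-\ve/2$ for large
$N$. Let $\cG_N$ be its intersection with the set $\cG$ of Lemma~\ref{lem:model},
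where $m=m_N$ and $T=c\sqrt N/\log N$. By \eqref{model} and \eqref{M2},
\[
  P_N(\cG_N^c)\,\le\,\ve/2+L_0M_N(\cG^c)\,\le\,\ve/2+4CL_0c\,\le\,\ve\,,
\]
if $c$ is small enough. For $G\ge0$ and $|t|\le T$, \eqref{model} also gives
\begin{equation}\label{transfer2}
  \E\bigl[\1_{\cG_N}\,G(X(t))\bigr]\,\le\,2L_0\int G\dd M_N\,.
\end{equation}
Taking $G=\1_A$ and using \eqref{M1}, we obtain \eqref{transfer}.
\end{proof}

We can now state the main result. A sequence of random variables is called
\emph{tight} if it is bounded in probability.

\begin{thm}\label{thm:main}
Assume Hypotheses~\ref{hyp}. Let $T_N=o(\sqrt N/\log N)$, and let $(t_N)$ be any
sequence with $|t_N|\le T_N$.\\[1mm]
1) For any $s>1$, the sequence $\sqrt N\,\|\mu_N(t_N)-\rho\|_{H^{-s}}$ is tight.
Moreover there is $C=C(\rho,s)$ such that \eqref{intro} holds with probability
tending to one.\\[1mm]
2) Let $F_N^{(k)}(t)$ be the density of $(x_1(t),\dots,x_k(t))$. If $k=k_N=o(N)$,
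then
\[
  \sup_{|t|\le T_N}\bigl\|F_N^{(k)}(t)-\rho^{\otimes k}\bigr\|_{L^1}
  \,\xrightarrow[N\to\infty]{}\,0\,.
\]
3) For any radial function $\varphi\in C_c^\infty(\R^2)$, the sequence
$\sum_i\varphi(x_i(t_N))-\sum_i\varphi(x_i(0))$ is tight.
\end{thm}

\begin{proof}
Fix $\ve\in(0,1/2)$, and take $N$ so large that Theorem~\ref{thm:transfer} applies
on $[-T_N,T_N]$.

1) Dirac masses are uniformly bounded in $H^{-s}$. By \eqref{SG} and
\eqref{transfer}, there is $c_s>0$, independent of $\ve$, such that
\begin{equation}\label{tail}
  P_N\Bigl(\cG_N\cap\bigl\{\sqrt N\,\|\mu_N(t)-\rho\|_{H^{-s}}>R\bigr\}\Bigr)
  \,\le\,2L\,e^{-c_sR^2}\,,\qquad|t|\le T_N\,.
\end{equation}
This gives tightness. By \eqref{weak}, the Fourier transforms of $\mu_N(t)$ and
$\mu_N(t')$ at frequency $\xi$ differ by at most $C\min(1,|t-t'||\xi|^2)$. Hence
$\|\mu_N(t)-\mu_N(t')\|_{H^{-s}}\le C|t-t'|^a$ if $0<a<\min(1,\frac{s-1}2)$. It is
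thus sufficient to prove \eqref{intro} on a grid of mesh $N^{-1/a}$, which has at
most $N^{1+1/a}$ points. We apply \eqref{tail} at each of them, with
$c_sR^2=(2+1/a)\log N$. The probability that \eqref{intro} fails is at most
$\ve+2L/N$, and $\ve$ is arbitrary.

2) Let $h_t$ be the density, with respect to $P_N$, of the law of $X(t)$
conditioned on $\cG_N$. Taking $A=\{h_t>\lambda\}$ in \eqref{transfer}, we find
$P_N(h_t>\lambda)\le(2L/\lambda)^{q/(q-1)}$. Hence $\E[h_t\log h_t]\le C_\ve$. As
$h_t$ is symmetric and $P_N$ is a product measure, the relative entropy of the
marginal of order $k$ is at most $C_\ve/\lfloor N/k\rfloor$. By Pinsker's
inequality, this marginal is $o(1)$-close to $\rho^{\otimes k}$ in $L^1$,
uniformly in $t$. Removing the conditioning changes it by at most $2\ve$.

3) Both $\varphi$ and $\Omega$ are smooth functions of $|x|^2$, the latter with
nonzero derivative. So $\nabla\varphi=f(\Omega)x$ for some
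$f\in C^\infty([0,\Omega_0])$ vanishing near zero, and we can take $U_f=\varphi$.
Almost surely,
\[
  \sum_i\varphi(x_i(t))-\sum_i\varphi(x_i(0))\,=\,Q_f(X(0))-Q_f(X(t))
  +\int_0^t(\cL\Psi_f)(X(t'))\dd t'\,.
\]
Since $\E Q_f^2\le C$, the first two terms are tight by \eqref{transfer}. By
\eqref{transfer2} and \eqref{M3}, the absolute value of the last term, multiplied
by $\1_{\cG_N}$, has expectation at most $C_\ve T_NN^{-1/2}\log N\to0$.
\end{proof}

\begin{rem}\label{rem:final}
The rate $N^{-1/2}$ in 1) is optimal, as it is attained at $t=0$. A nonzero
collision term of order $1/N$ would make the difference in 3) grow linearly in
time, so 3) confirms the vanishing of that term found in \cite{CL}. We do not
claim that the time scale is optimal. The formal theory \cite{FC} predicts that
monotone vortices relax only through three-body effects, after a time of order
$N^2$, and this remains open. Our proof stops at $\sqrt N$ because the three-body
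term in \eqref{LPsi} is estimated in absolute value, without using its
oscillations in time.
\end{rem}

\appendix

\section{Appendix}

\subsection{Two probabilistic inequalities}\label{ssecA1}

Let $h$ be a degenerate function of $j\le3$ variables, and let $1\le r\le2$. Then
\begin{equation}\label{vBE}
  \Bigl\|\sum\nolimits^*_{i_1,\dots,i_j\le k}h(x_{i_1},\dots,x_{i_j})\Bigr\|_{L^r(P_N)}
  \,\le\,C\,k^{j/r}\,\|h\|_{L^r(\rho^{\otimes j})}\,,
\end{equation}
with a universal constant. Indeed, one splits the sum according to the order of
the indices. One then applies $j$ times the inequality
$\E|\sum d_i|^r\le2\sum\E|d_i|^r$ for martingale differences \cite{vBE}, starting
with the largest index.

Next, let $\xi_i$ be independent centered random vectors in a Hilbert space or in
$L^4(\rho)$. Assume that $\|\xi_i\|\le c_i$ and $\sum c_i^2\le\sigma^2$. There is a
universal constant $C_*$ such that
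\begin{equation}\label{SG}
  \E\exp\Bigl(\frac{\|\sum\xi_i\|^2}{C_*\sigma^2}\Bigr)\,\le\,2\,.
\end{equation}
Indeed, expanding the second or the fourth power of the norm gives
$\E\|\sum\xi_i\|\le3^{1/4}\sigma$. By the bounded differences inequality
\cite{McD}, the norm exceeds its mean by $t$ with probability at most
$e^{-t^2/(2\sigma^2)}$.

\subsection{The kernel of $f(S)-f(\Omega)$}\label{ssecA2}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
We use the classical expansion of a function of a perturbed operator, see
\cite{BS}. Extend $f$ to a compactly supported $C^4$ function on $\R$. Then
$f(s)=\int e^{its}\hat f(t)\dd t$ with $\int(1+|t|)^3|\hat f(t)|\dd t<\infty$.
Applying Duhamel's formula twice, we obtain
\begin{align}
  e^{itS}-e^{it\Omega}\,&=\,-i\int_0^te^{i(t-s)\Omega}\,V\,e^{isS}\dd s\label{Duh}\\
  &=\,-i\int_0^te^{i(t-s)\Omega}Ve^{is\Omega}\dd s
  -\int_0^t\!\!\int_0^se^{i(t-s)\Omega}Ve^{i(s-s')S}Ve^{is'\Omega}\dd s'\dd s\,.\nonumber
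\end{align}
Let $\gamma_x=w^{1/2}\Gamma(x,\cdot)$ and $k_t(x,y)=\int\gamma_x\,e^{itS}\gamma_y\dd z$.
The kernel of $Ve^{itS}V$ is $w(x)^{1/2}k_t(x,y)w(y)^{1/2}$. Integrating against
$\hat f$, we get $b=-f^{[1]}\Gamma+\tilde b$, where
\begin{align*}
  f^{[1]}(x,y)\,&=\,\int_0^1f'\bigl(s\Omega(x)+(1-s)\Omega(y)\bigr)\dd s\,,\\
  \tilde b(x,y)\,&=\,-\int_\R\hat f(t)\int_0^t\!\!\int_0^s
  e^{i(t-s)\Omega(x)+is'\Omega(y)}\,k_{s-s'}(x,y)\dd s'\dd s\dd t\,.
\end{align*}

By \eqref{decay} and \eqref{Gambd}, the norms $\|\gamma_x\|_{L^2}$,
$\|\gamma_x\|_{L^3}$ and $\|\nabla_x\gamma_x\|_{L^{3/2}}$ are bounded uniformly in
$x$. In particular $|V\xi|\le Cw^{1/2}\|\xi\|_{L^2}$, so $V$ maps $L^2$ into $L^3$.
Then \eqref{Duh} gives $\|e^{itS}\gamma_y\|_{L^3}\le C(1+|t|)$. Therefore
\[
  |k_t(x,y)|\le C\|\gamma_y\|_{L^2}\,,\qquad|\nabla_xk_t(x,y)|\le C(1+|t|)\,,
\]
and similarly for $\nabla_yk_t$. It follows that $\tilde b$ is bounded and
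Lipschitz, with $|\tilde b(x,y)|\le C\|\gamma_y\|_{L^2}$.

The function $f^{[1]}$ is bounded, and $|\nabla_xf^{[1]}|\le C(1+|x|)^{-1}$. With
\eqref{Gambd}, this gives the first two bounds in \eqref{bbd}. The third one holds
because $\nabla_x\log|x-y|$ is orthogonal to $K(x-y)$, whereas
$|\nabla_x\log\max(|x|,|y|)|\le|x|^{-1}$.

The kernel $b$ is real and symmetric because $f(S)-f(\Omega)$ is a real
selfadjoint operator. It inherits the invariance under $O(2)$, and the vanishing
angular means, from $\Gamma$. Finally, $b$ is continuous off the diagonal and
$b(\cdot,y)$ is bounded in $L^5(\rho)$, which gives the continuity in $L^4(\rho)$.
As $|y|\to\infty$, $\Gamma(\cdot,y)$ tends to zero pointwise and stays bounded in
$L^5(\rho)$. So it tends to zero in $L^4(\rho)$, and $\|\gamma_y\|_{L^2}\to0$.
\end{proof}

\subsection{Exponential moments of the remainders}\label{ssecA3}

\begin{proof}[Proof of Lemma~\ref{lem:exp}]
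The law $P_N$, and the condition $\int|\zeta_n|^2\dd\mu_N\le2a_n^2$, are invariant
under the changes of sign $x_i\mapsto-x_i$. We condition on the pairs
$\{\pm x_i\}$ and apply \eqref{SG} with $\sigma^2=2a_n^2$. By \eqref{an}, this
gives the bound on $Z'$ for large $n$.

To estimate $Q'$, we decouple the sum. Let $\mathcal J$ be a uniformly distributed
random subset of $\{1,\dots,N\}$. Then
\[
  -\lambda Q'\,=\,\E_{\mathcal J}\sum_{i\notin\mathcal J}H_{\mathcal J}(x_i)\,,\qquad
  H_{\mathcal J}(x)\,=\,-2\lambda\int r_n(x,y)\dd\mu_{\mathcal J}(y)\,,\qquad
  \mu_{\mathcal J}=\frac1N\sum_{j\in\mathcal J}\delta_{x_j}\,.
\]
By Jensen's inequality, it is sufficient to bound the expectation of
$\1_{\mathcal V}\exp\sum_{i\notin\mathcal J}H_{\mathcal J}(x_i)$ by $2$ for each fixed
$\mathcal J$. Here $\mathcal V\supset\mathcal V_n$ is the event that
$\mu_{\mathcal J}(\Delta)\le2\rho(\Delta)$ for all cells. It depends only on
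$(x_j)_{j\in\mathcal J}$. We claim that, for large $n$,
\begin{equation}\label{Hexp}
  \int e^{2|H_{\mathcal J}|}\rho\dd x\,\le\,C_\lambda^2\quad\hbox{on }\mathcal V\,,
\end{equation}
where $C_\lambda$ is independent of $n$, $N$ and $\mathcal J$.

On $\mathcal V$ we have
$\int|b_n(x,y)|\dd\mu_{\mathcal J}(y)\le2\sup_x\|b(x,\cdot)\|_{L^1(\rho)}$. So
\eqref{bbd} gives
$2|H_{\mathcal J}(x)|\le\lambda'+\lambda'\int\ell(x,y)\dd\mu_{\mathcal J}(y)$, where
$\lambda'\ge1$ depends only on $\lambda$ and $\rho$. Let
$\vartheta_0=\pi/(8\lambda')$ and assume that $n\ge\pi/\vartheta_0$. Each of the $2n$
sectors has mass at most $1/n$ for $\mu_{\mathcal J}$. The set
$\{y\,;\,|\vartheta(x,y)|<\vartheta_0\}$ therefore has mass at most
$4\vartheta_0/\pi=1/(2\lambda')$. We apply Jensen's inequality to the restriction of
$2\lambda'\mu_{\mathcal J}$ to this set, and bound $\ell$ by $\log(2\pi/\vartheta_0)$
elsewhere. This gives
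\[
  \exp\Bigl(\lambda'\int\ell(x,y)\dd\mu_{\mathcal J}(y)\Bigr)\,\le\,
  \Bigl(\frac{2\pi}{\vartheta_0}\Bigr)^{\lambda'}
  \Bigl(1+2\lambda'\int e^{\ell(x,y)/2}\dd\mu_{\mathcal J}(y)\Bigr)\,.
\]
As $\rho$ is radial, $\int e^{\ell(x,y)/2}\rho(x)\dd x$ is a finite constant
independent of $y$, and \eqref{Hexp} follows.

The function $H_{\mathcal J}$ has zero mean, and $e^t\le1+t+t^2e^{|t|}$. By
\eqref{Hexp} we thus have
$\int e^{H_{\mathcal J}}\rho\dd x\le1+C_\lambda\|H_{\mathcal J}\|_{L^4(\rho)}^2$ on
$\mathcal V$. Integrating first over the variables $x_i$ with $i\notin\mathcal J$,
we obtain
\[
  \E\Bigl[\1_{\mathcal V}\exp\sum_{i\notin\mathcal J}H_{\mathcal J}(x_i)\Bigr]
  \,\le\,\E\exp\bigl(C_\lambda N\|H_{\mathcal J}\|_{L^4(\rho)}^2\bigr)\,.
\]
Now $H_{\mathcal J}$ is a sum of at most $N$ independent centered vectors of
$L^4(\rho)$, each of norm at most $2\lambda a_n/N$. By \eqref{SG}, the right-hand
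side is at most $2$ as soon as $4C_*C_\lambda\lambda^2a_n^2\le1$. In view of
\eqref{an}, this holds for large $n$.
\end{proof}

\end{document}
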